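\documentclass[11pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmi}{Theorem}
\newtheorem{crli}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bz}{\mathbf{Z}}
\newcommand{\ff}{\mathbf{F}}
\newcommand{\al}{\mathbf{A}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\heb}{\mathrm{h}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title{Modular forms, Tanner codes and sofic entropy}
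\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the measure sofic entropy of a single action can take different non-negative values. Every countable non-abelian free group has a mixing action for which each element of $\{-\infty\}\cup[0,\infty]$ is the sofic entropy along some chain of finite index normal subgroups. The same holds for $\PSL_2(\bz)$, for the other non-dihedral free products of residually finite groups, and for a group with property (T).

The examples come from Hilbert modular forms modulo $p$. They also show that a positive sofic entropy can be smaller than the Rokhlin entropy, even for a factor of a Bernoulli shift, and that L\"uck approximation fails for free groups in every characteristic $p\geq5$.
\end{abstract}

\maketitle

\section*{Introduction}

Sofic entropy was introduced by Bowen \cite{Bowen10} and developed by Kerr and Li \cite{KL,Kerr13}. It is the exponential growth rate of the number of finite models of a probability measure preserving (pmp) action. The models live on a sofic approximation of the group, which has to be chosen in advance. The most classical choice is a \textit{normal chain}, that is, a decreasing sequence $(N_n)_n$ of finite index normal subgroups with trivial intersection. We write $\heb_{(N_n)}$ for the entropy with respect to the actions on the quotients $G/N_n$.

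For amenable groups and for Bernoulli shifts the approximation plays no role. Carderi \cite{Carderi} proved that in general it does. For free groups and for $\PSL_k(\bz)$ he found a continuum of normal chains such that each of the associated profinite actions has entropy $0$ along its own chain and $-\infty$ along the others. For every $r\geq0$ he also gave an action with entropies $r$ and $-\infty$. In these examples one approximation carries no models at all, and he left open whether two different non-negative values can occur.

Airey, Bowen and Lin \cite{ABL} later obtained two positive values for the \textit{topological} entropy of a subshift, and Li and Liu \cite{LL} showed that sofic mean dimension depends on the approximation. To our knowledge the problem for measure entropy has remained open; see \cite{Bowen20} for a survey. We show that one action can take all conceivable values.

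\begin{thmi}\label{thma}
Let $G$ be one of the following groups:
\begin{itemize}
\item a free product of two non-trivial countable residually finite groups, not both of order $2$, for instance a countable non-abelian free group or $\PSL_2(\bz)$;
\item the property (T) group $\EL_3(\ff_2[\Alt(5)*\Alt(5)])$.
\end{itemize}
There is a mixing pmp action $a$ of $G$ on a standard probability space such that for every $t\in\{-\infty\}\cup[0,\infty]$ there is a normal chain $(N_n)_n$ with $\heb_{(N_n)}(a)=t$.
\end{thmi}

If the value $-\infty$ is not required, then $a$ can be taken algebraic, that is, an action by automorphisms of a compact abelian group with its Haar measure. It is irrelevant throughout whether entropy is defined with an ultrafilter or with a $\limsup$.

The Rokhlin entropy of an ergodic action is the infimum of the Shannon entropies of its generating partitions. It bounds every sofic entropy from above, and a companion problem asks whether the two agree whenever the latter is not $-\infty$. They do not.

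\begin{crli}\label{crlb}
Every group in Theorem \ref{thma} has a mixing algebraic action with a finite generating partition whose sofic entropy takes infinitely many positive values along normal chains. In particular, for some normal chain,
\[0<\heb_{(N_n)}<\heb^{\mathrm{Rok}}<\infty.\]
\end{crli}

The examples of \cite{Carderi} are explained by weak containment, which decides whether models exist. The next theorem shows that the dependence persists for actions which have models on every approximation.

\begin{thmi}\label{thmc}
The group $F_2\times F_2$ has an algebraic subshift of finite type whose Haar measure is a factor of a Bernoulli shift with finite base, and whose sofic entropy takes infinitely many values along normal chains. Its entropy is positive and finite for every sofic approximation.
\end{thmi}

\subsection*{Tanner codes}

The entropy of a linear subshift over a finite field is governed by the dimensions of its spaces of periodic points, see Gaboriau and Seward \cite{GS}. Low-density parity-check codes were used in this way by Austin, Bowen and Shriver \cite{ABS}. In characteristic zero, normalized dimensions of this kind have a limit which is independent of the chain, by L\"uck's theorem \cite{Luck}. The same has been conjectured over all fields, see \cite{Jaikin}. Our starting point is a counterexample.

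\begin{thmi}\label{thmd}
For every prime $p\geq 5$ there are a finitely generated free group $\Gamma$, a matrix over $\ff_p[\Gamma]$ and two normal chains of $\Gamma$ along which the normalized ranks of the matrix converge to different limits.
\end{thmi}

The matrix is the parity-check matrix of a Tanner code \cite{Tanner} with at least as many constraints as unknowns. On suitable cyclic covers of the underlying graph, the code has very small rate. But the graph is the dual graph of the supersingular locus of a Hilbert modular surface, and on its congruence covers the modular forms of weight $2$ give a code of positive rate.

Evaluating modular forms at supersingular points to obtain codes goes back to Tsfasman, Vl\u{a}du\c{t} and Zink \cite{TVZ}; see \cite{Maeda} for Siegel varieties. The problem of finding Tanner codes much larger than the count of constraints predicts was studied by Dinur, Liu and Zhang \cite{DLZ}. Recent constructions, made for other purposes, are in \cite{KT,LLHL,Li}. We do not use them.

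Section \ref{sec:codes} constructs the codes. Section \ref{sec:chains} places infinitely many copies of $\Gamma$ in $G$, on which a normal chain can be prescribed independently. Section \ref{sec:entropy} computes the entropies.

Theorem \ref{thma} is optimal as regards the set of values, but we do not know whether it holds for every non-amenable residually finite group. In particular our method does not reach $\PSL_k(\bz)$ for $k\geq3$.

\section{Tanner codes}\label{sec:codes}

In this section we construct a code on a finite graph which behaves in opposite ways on two towers of covers.

\subsection{Codes on covering graphs}

\begin{dfn}
A \textbf{Tanner system} consists of a finite field $\ff$, integers $2\leq r\leq s$, a finite connected $2s$-regular graph $Y=(V,E)$ without loops and, for each vertex $v$, a subspace $C_v\subset\ff^{E(v)}$ which projects isomorphically onto every set of $r$ coordinates. Here $E(v)$ is the set of edges at $v$.
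\end{dfn}

For a covering $Y'\to Y$, let $C(Y')$ be the space of $\ff$-valued functions on the edges of $Y'$ which belong to $C_v$ around every vertex above $v$. Let $T$ be the universal cover of $Y$. The deck group $\Gamma$ is free, with a basis $\gamma_1,\ldots,\gamma_d$, $d\geq2$. Choosing a lift of each edge, we view
\[Z:=C(T)\]
as a subshift of finite type of $(\ff^E)^\Gamma$. For a subgroup $\Lambda$ of finite index, the space of $\Lambda$-fixed points is $Z^\Lambda=C(\Lambda\backslash T)$, and we put
\[\rho(\Lambda):=\frac{\dim Z^\Lambda}{[\Gamma:\Lambda]}.\]

\begin{lem}\label{lem:cyclic}
There is a homomorphism $\theta:\Gamma\to\bz$ such that $\rho(\Lambda)\leq |E|/m$ whenever $m\geq1$ and $\theta(\Lambda)\subset m\bz$.
\end{lem}
\begin{proof}
Orient $Y$ along an Euler tour, so that every vertex has $s$ incoming edges. Choose a height function on the vertices of $T$ which increases by $1$ along each oriented edge. Every $\gamma\in\Gamma$ shifts it by a constant $\theta(\gamma)$.

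If $\theta(\Lambda)\subset m\bz$, then heights modulo $m$ are defined on $\Lambda\backslash T$. Divide the edges into $m$ classes according to the height of their origin. The edges entering a vertex of height $j+1$ lie in class $j$. Since $s\geq r$, the values of a codeword on class $j$ determine its values on class $j+1$, and hence everywhere. The smallest class has at most $|E|[\Gamma:\Lambda]/m$ edges.
\end{proof}

\subsection{Hilbert modular surfaces}

Fix a prime $p\geq5$ and a real quadratic field $K$, with ring of integers $O$, in which $p$ is inert. Let $W$ be the ring of Witt vectors of $\overline\ff_p$. For $n\geq0$, let $M_n$ be the moduli scheme over $W$ of principally polarized abelian surfaces with real multiplication by $O$ and a symplectic level $3^{n+1}$ structure. The Weil pairings are normalized by a fixed compatible system of roots of unity.

Let $S_n$ be the special fibre and let $\omega$ be the Hodge line bundle. Let $H_n$ be the principal congruence subgroup of level $3^{n+1}$ of the corresponding Hilbert modular group. We use the following known facts.

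\begin{thm}\label{thm:hilbert}\leavevmode
\begin{enumerate}
\item \textup{(\cite{Rapoport,DP})} The scheme $M_n$ is smooth over $W$, and $S_n$ is a connected surface with canonical bundle $\omega^2$. The map $M_n\to M_0$ is finite \'etale of degree $[H_0:H_n]$ and is compatible with $\omega$. The $W$-module $H^0(M_n,\omega^2)$ is free, and its rank is the dimension of the space of complex Hilbert modular forms of weight $(2,2)$ for $H_n$.
\item \textup{(\cite{Savin})} There is $c>0$ such that this dimension is at least $c\,[H_0:H_n]$ for all large $n$.
\item \textup{(\cite{Stamm,BG,Goren})} The zero divisor $D_n$ of the Hasse invariant $h\in H^0(S_n,\omega^{p-1})$ is the supersingular locus. It is non-empty, reduced and has normal crossings. Its irreducible components are projective lines, each containing $p^2+1$ crossing points.
\item \textup{(\cite{Stamm}, \cite[\S4]{KR})} The tower of dual graphs of the curves $D_n$ is the tower $\Delta_n\backslash T$, where $T$ is the Bruhat--Tits tree of $\SL_2(K_p)$. Here $\Delta_n$ is the group of elements of reduced norm $1$, congruent to $1$ modulo $3^{n+1}$, in a suitable maximal $O[1/p]$-order of the totally definite quaternion algebra over $K$ which splits at all finite places. The group $\Delta_0$ acts freely on $T$.
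\end{enumerate}
\end{thm}

Statement (2) is the limit multiplicity formula for the holomorphic discrete series. In the references, (4) is written as an adelic double quotient, which takes the above form by strong approximation.

\subsection{The congruence tower}

\begin{thm}\label{thm:rate}
For every prime $p\geq5$ there are a Tanner system in characteristic $p$, a normal chain $(\Gamma_n)_n$ of its group $\Gamma$ and $c>0$ such that $\rho(\Gamma_n)\geq c$ for all $n$.
\end{thm}
\begin{proof}
By adjunction, the dualizing sheaf of $D_n$ is the restriction of $\omega^2\otimes\omega^{p-1}=\omega^{p+1}$. On a component it has degree $-2+(p^2+1)$. Hence $\omega$ has degree $p-1$ on every component.

It follows that $H^0(S_n,\omega^j)=0$ for $j<0$. Indeed, a section vanishes on every component of the reduced divisor $D_n$, so it is $h$ times another section of negative weight. It is therefore divisible by all powers of $h$, and it is zero because $S_n$ is integral and $D_n$ is non-empty.

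The kernel of the restriction $H^0(S_n,\omega^2)\to H^0(D_n,\omega^2)$ is $h\cdot H^0(S_n,\omega^{3-p})$, which we have just seen to vanish. Moreover $H^0(M_n,\omega^2)/p$ injects into $H^0(S_n,\omega^2)$, by flatness. So Theorem \ref{thm:hilbert} gives, for large $n$,
\begin{equation}\label{eq:forms}
\dim H^0(D_n,\omega^2)\geq c\,[H_0:H_n].
\end{equation}

Let $Y$ be the dual graph of $D_0$, and choose a basis of the fibre of $\omega^2$ at each crossing point. For a vertex $v$, let $C_v$ be obtained by evaluating the sections of $\omega^2$ over the line $v$ at its crossing points. These are the sections of $\co(2p-2)$ on $\mathbf P^1$, so $C_v$ projects isomorphically onto any $r=2p-1$ coordinates. We have $s=(p^2+1)/2\geq r$. The finitely many spaces $C_v$ are defined over a finite field $\ff\subset\overline\ff_p$, so we obtain a Tanner system.

Its group is $\Gamma=\Delta_0$, and $\Gamma_n:=\Delta_n$ is a normal chain. The map $D_n\to D_0$ is \'etale of degree $[H_0:H_n]$. It sends each line isomorphically onto a line, since $\mathbf P^1$ is simply connected. Thus $[\Gamma:\Gamma_n]=[H_0:H_n]$. A section over $D_n$ is a family of sections over its lines which agree at the crossings, whence
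\[H^0(D_n,\omega^2)=C(\Gamma_n\backslash T)\otimes_\ff\overline\ff_p.\]
We conclude by \eqref{eq:forms}, after discarding finitely many terms.
\end{proof}

We fix such a system for the rest of the paper. For $m\in\{1,2,\ldots,\infty\}$ set
\[\Gamma_{n,m}:=\Gamma_n\cap\theta^{-1}\big(\gcd(m,n!)\,\bz\big),\qquad\text{where }\gcd(\infty,n!):=n!.\]
Each $(\Gamma_{n,m})_n$ is a normal chain, and for fixed $n$ only finitely many of these subgroups are distinct. For finite $m$, the index of $\Gamma_{n,m}$ in $\Gamma_n$ is at most $m$ and $Z^{\Gamma_n}\subset Z^{\Gamma_{n,m}}$. Together with Lemma \ref{lem:cyclic}, this gives
\begin{equation}\label{eq:rates}
\frac cm\leq\rho(\Gamma_{n,m})\leq\frac{|E|}m\quad(m\leq n),\qquad\qquad\lim_n\rho(\Gamma_{n,\infty})=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmd}]
The space $Z$ is the kernel of a matrix over $\ff[\Gamma]$, and $\rho(\Lambda)$ is the normalized nullity of this matrix on $\Gamma/\Lambda$. Restrict scalars to $\ff_p$, and compare $(\Gamma_{n,\infty})_n$ with a subsequence of $(\Gamma_n)_n$ along which $\rho$ converges.
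\end{proof}

\section{Chains in free products}\label{sec:chains}

In this section we transport normal chains from $\Gamma$ to the groups of Theorem \ref{thma}. The method is the classical small cancellation proof that free products are SQ-universal \cite[V.10]{LS}.

\subsection{Small cancellation}

The length $|u|$ of an element of a free product is the number of letters in its normal form. We use the condition $C'(\lambda)$ over free products as in \cite[V.9]{LS}.

\begin{thm}\label{thm:sc}
Let $P$ be a free product of finitely many finite groups. Let $Q$ be its quotient by finitely many cyclically reduced relators satisfying $C'(1/10)$.
\begin{enumerate}
\item \textup{(\cite[V.9.3, V.9.4]{LS})} The free factors embed in $Q$. If $u\neq1$ is trivial in $Q$, then the normal form of $u$ contains a subword of length greater than $\frac7{10}|R|$ which, apart possibly from its two end letters, is a subword of a cyclic permutation of $R^{\pm1}$ for some relator $R$.
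\item \textup{(\cite{EN}, or \cite{MS} with \cite{Agol})} The group $Q$ is residually finite.
\end{enumerate}
\end{thm}

\subsection{Prescribing a chain}

For $n\geq0$, let $\cn_n$ be a finite family of finite index normal subgroups of $\Gamma$. Assume that no $\gamma_i$ lies in a member of any $\cn_n$, and that each $\gamma\neq1$ lies in a member of $\cn_n$ for only finitely many $n$. A normal chain $(\Lambda_n)_n$ is \textbf{admissible} if $\Lambda_n\in\cn_n$ for all $n$. We assume that admissible chains exist.

\begin{prop}\label{prop:chains}
Let $G$ be as in Theorem \ref{thma}. There are embeddings $\iota_k:\Gamma\to G$, $k\geq0$, with the following property. Given an admissible chain $(\Lambda_{k,n})_n$ for each $k$, there is a normal chain $(N_n)_n$ of $G$ such that, for every $k$,
\begin{enumerate}
\item $\iota_k^{-1}(N_n)=\Lambda_{k,n}$ for all $n\geq k$;
\item $\bigcap_n N_n\iota_k(\Gamma)=\iota_k(\Gamma)$.
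\end{enumerate}
\end{prop}

\begin{proof}[Proof for free products]
Write $G=A*B$ with $|B|\geq3$. Fix $a\in A\setminus\{1\}$ and distinct $b,b'\in B\setminus\{1\}$. Choose finite quotients $A_n$ of $A$ and $B_n$ of $B$ in which $a,b,b'$ and $b^{-1}b'$ survive, and such that every non-trivial element survives for all large $n$. Enumerate $G$ as $g_0=1,g_1,\ldots$.

We proceed in stages. Stage $n$ defines $\iota_n$ and finitely many finite index normal subgroups $K_\lambda$ of $G$, indexed by $\lambda\in\cn_n^{n+1}$.

\smallskip
\textit{The words.} Let $e$ be a common multiple of the indices of the subgroups produced before stage $n$. Take $L$ larger than all exponents used so far, and so large that $[L,2L]$ contains $100d$ multiples of $e$. For $i\leq d$ put
\[w_{n,i}:=(ab)^{u_1}(ab')^{u_2}\cdots(ab)^{u_{99}}(ab')^{u_{100}},\]
where the exponents are such multiples and none is used twice, in the same word or in different words. Define $\iota_n(\gamma_i):=w_{n,i}$. Then $\iota_n(\Gamma)$ lies in all the subgroups produced at earlier stages.

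\smallskip
\textit{The quotients.} For $\lambda=(\Lambda_0,\ldots,\Lambda_n)\in\cn_n^{n+1}$ consider
\[P_\lambda:=A_n*B_n*\Gamma/\Lambda_0*\cdots*\Gamma/\Lambda_n\]
with the relators $R_{k,i}:=w_{k,i}\gamma_{k,i}^{-1}$ for $k\leq n$ and $i\leq d$. Here $\gamma_{k,i}\neq1$ is the image of $\gamma_i$ in the factor $\Gamma/\Lambda_k$.

These relators satisfy $C'(1/10)$. To see this, delete the letters of $A_n$ from a cyclic word $R^{\pm1}$. What remains is the letter $\gamma_{k,i}^{\mp1}$ and $100$ runs of equal letters, whose lengths are the exponents. As the exponents are all distinct, two consecutive complete runs determine the relator, its orientation and the position in it. If the exponents of $R$ lie in $[L,2L]$, then every subword of length $15L$ contains two such runs together with the letters that delimit them. So a piece of $R$ is shorter than $20L$, while $|R|>200L$.

Let $Q_\lambda$ be the quotient and let $\pi_\lambda:G\to Q_\lambda$ be the natural map. By Theorem \ref{thm:sc}, the map $\pi_\lambda\iota_k$ has kernel $\Lambda_k$ for $k\leq n$. By the same theorem, $Q_\lambda$ has a finite quotient which is injective on the finite set
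\[\bigcup_{j,k\leq n}\pi_\lambda\big(g_j\iota_k(\Gamma)\big).\]
Let $K_\lambda$ be the kernel of the map from $G$ to this finite group. This completes stage $n$.

\smallskip
\textit{The chain.} Given admissible chains, put $\lambda_n:=(\Lambda_{0,n},\ldots,\Lambda_{n,n})$ and
\[N_n:=K_{\lambda_0}\cap\cdots\cap K_{\lambda_n}.\]
The group $\iota_k^{-1}(K_{\lambda_j})$ is $\Gamma$ for $j<k$ and $\Lambda_{k,j}$ for $j\geq k$. This proves (1), and shows that $\iota_k$ is injective.

For (2), fix $g\notin\iota_k(\Gamma)$. By the choice of $K_{\lambda_n}$, it is enough to prove that $\pi_{\lambda_n}(g)\notin\pi_{\lambda_n}\iota_k(\Gamma)$ for large $n$. Let
\[P:=A*B*\Gamma^{(0)}*\Gamma^{(1)}*\cdots,\]
where the $\Gamma^{(l)}$ are copies of $\Gamma$. Let $\tau:P\to G$ be the retraction given by $\iota_l$ on $\Gamma^{(l)}$. The words $R_{l,i}$ make sense in $P$ and lie in $\ker\tau$. Choose $u\in P$ of minimal length with $\tau(u)\in g\iota_k(\Gamma)$. Then $u\neq1$, and its last letter is not in $\Gamma^{(k)}$.

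Only finitely many relators have length less than $2|u|$. For large $n$, the letters of $u$, of these relators and of their inverses remain distinct and non-trivial in $P_{\lambda_n}$. Let $\bar u$ be the image of $u$ there.

Suppose that $\pi_{\lambda_n}(g)\in\pi_{\lambda_n}\iota_k(\Gamma)$. Then $\bar uq$ is trivial in $Q_{\lambda_n}$ for some $q\in\Gamma/\Lambda_{k,n}$, although $\bar uq\neq1$ in $P_{\lambda_n}$. Apply Theorem \ref{thm:sc} and remove the two end letters of the subword. We find that $\bar u$ contains more than $\frac7{10}|R|-2>\frac12|R|$ consecutive letters of a cyclic word $R^{\pm1}$. In particular $|R|<2|u|$, so the same coincidence holds in $P$. Replacing this subword by the inverse of its complement in $R^{\pm1}$ shortens $u$ without changing $\tau(u)$, a contradiction.

Finally, (2) gives $\bigcap_nN_n\subset\iota_0(\Gamma)$, and then (1) shows that this intersection is trivial.
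\end{proof}

\subsection{A property (T) group}

Let $L:=\Alt(5)*\Alt(5)$ and $G:=\EL_3(\ff_2[L])$. The ring $\ff_2[L]$ is finitely generated, so $G$ has property (T) by \cite{EJ}.

\begin{proof}[Proof of Proposition \ref{prop:chains} for this group]
The group $L$ is perfect, so by Whitehead's lemma $f\mapsto\diag(f,1,1)$ embeds $L$ in $G$. Take the embeddings $\iota_k$ and the chain $(N_n)_n$ constructed above for $L$. Let $\widetilde N_n$ be the kernel of $G\to\EL_3(\ff_2[L/N_n])$. This is a normal chain with $\widetilde N_n\cap L=N_n$, which gives (1).

Suppose that $g\in\widetilde N_n\iota_k(\Gamma)$ for all $n$. For large $n$, the map $L\to L/N_n$ is injective on the finite set formed by $1$ and the supports of the entries of $g$. Hence $g=\diag(f,1,1)$ for some $f\in L$. This element lies in $\bigcap_nN_n\iota_k(\Gamma)=\iota_k(\Gamma)$, which gives (2).
\end{proof}

\section{Sofic entropy}\label{sec:entropy}

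In this section we turn the estimates \eqref{eq:rates} into entropy computations and prove the remaining results of the introduction.

\subsection{Periodic points}

Let $G$ be a countably infinite group with a normal chain $(N_n)_n$, and write $v_n:=[G:N_n]$. Let $\al=\prod_k\al_k$ be a finite or countable product of finite sets. The group acts on $\al^G$ by $(gx)(g')=x(g^{-1}g')$. For a periodic point $x$, let $P_x$ be the uniform measure on its orbit. For a weak$^*$ open set $\co$ of invariant probability measures, let $\Omega_n(\co)$ be the set of $N_n$-fixed points $x$ with $P_x\in\co$.

Kerr's definition of entropy can be computed on any generating algebra \cite{Kerr13}. On the algebra of clopen sets depending on the coordinate at the identity, it reads
\begin{equation}\label{eq:def}
\heb_{(N_n)}(\mu)=\sup_{K}\ \inf_{\co\ni\mu}\ \limsup_n\frac1{v_n}\log\big|\mathrm{pr}_K\,\Omega_n(\co)\big|,
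\end{equation}
where $\mathrm{pr}_K$ keeps the factors $\al_k$ with $k\leq K$. All our estimates hold for all large $n$, so they also apply to ultralimits.

\begin{dfn}
Let $\al$ be finite and $t\geq0$. An invariant measure $\mu$ on $\al^G$ has \textbf{periodic entropy} $t$ along $(N_n)_n$ if the following hold for every $\eps>0$.
\begin{itemize}
\item[(U)] For some $\co\ni\mu$ we have $|\Omega_n(\co)|\leq e^{(t+\eps)v_n}$ for all large $n$.
\item[(L)] For every $\co\ni\mu$ and all large $n$, there is an invariant measure $\nu\in\co$ carried by the $N_n$-fixed points, all of whose atoms have mass at most $e^{-(t-\eps)v_n}$.
\end{itemize}
\end{dfn}

An ergodic measure $\mu$ is an extreme point of the compact convex set of invariant measures. By compactness we get the following fact.
\begin{itemize}
\item[(E)] Given $\co\ni\mu$ and $\eps>0$, there is $\co'\ni\mu$ such that every probability distribution on invariant measures with barycentre in $\co'$ gives mass at least $1-\eps$ to $\co$.
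\end{itemize}

\begin{lem}\label{lem:product}
Let $(\mu_k)_k$ be a finite or countable family of measures with periodic entropies $t_k$ along $(N_n)_n$. If $\mu=\prod_k\mu_k$ is ergodic, then $\heb_{(N_n)}(\mu)=\sum_kt_k$.
\end{lem}
\begin{proof}
The upper bound follows from (U), applied to the factors $k\leq K$.

For the lower bound, fix $K$, $\eps$ and $\co\ni\mu$. Let $\co'$ be given by (E) with error $1/2$. Take the measures provided by (L) on a sufficiently long initial segment of the factors, and a Dirac mass at a constant configuration on the others. For large $n$, their product $\nu$ lies in $\co'$. Since $\nu=\int P_x\,d\nu(x)$, we get $\nu(\Omega_n(\co))\geq1/2$. The bound on the atoms now gives
\[|\mathrm{pr}_K\Omega_n(\co)|\geq\frac12\exp\Big(v_n\sum_{k\leq K}(t_k-\eps)\Big).\qedhere\]
\end{proof}

Given an embedding $\iota:\Gamma\to G$ and an invariant measure $\mu$ on $\al^\Gamma$, the \textit{coinduced} measure $\mu^\iota$ on $\al^G$ puts independent copies of $\mu$ on the cosets $g\iota(\Gamma)$. It is mixing if $\mu$ is. Indeed, as $g\to\infty$ among the elements taking one fixed coset to another, the induced translation tends to infinity in $\Gamma$.

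\begin{lem}\label{lem:coind}
Suppose that $\bigcap_nN_n\iota(\Gamma)=\iota(\Gamma)$, and that $\mu$ is ergodic with periodic entropy $t$ along $(\iota^{-1}(N_n))_n$. Then $\mu^\iota$ has periodic entropy $t$ along $(N_n)_n$.
\end{lem}
\begin{proof}
The set $G/N_n$ splits into $o(v_n)$ orbits under right multiplication by $\iota(\Gamma)$, each a copy of $\Gamma/\iota^{-1}(N_n)$. So an $N_n$-fixed point $x$ is a family of $\iota^{-1}(N_n)$-fixed points $x_j\in\al^\Gamma$, one for each orbit. The marginal of $P_x$ on $\iota(\Gamma)$ is the average of the $P_{x_j}$.

Let $\co\ni\mu$ be as in (U). If $P_x$ is close enough to $\mu^\iota$, then by (E) we have $P_{x_j}\in\co$ for all but a proportion $\eps$ of the orbits. The number of such $x$ is at most $2^{o(v_n)}e^{(t+\eps)v_n}|\al|^{\eps v_n}$. This proves (U).

For (L), choose the $x_j$ independently with the law $\nu$ given by (L) for $\mu$. The law of $x$ is $G$-invariant and satisfies the bound on atoms. By hypothesis, finitely many distinct cosets of $\iota(\Gamma)$ fall into distinct orbits when $n$ is large. Hence this law is as close to $\mu^\iota$ as we wish, provided that $\nu$ is close to $\mu$ and $n$ is large.
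\end{proof}

\subsection{Linear subshifts}

A \textit{linear subshift} is a closed invariant subspace $X\subset(\ff^q)^G$. Let $X^\perp\subset\ff[G]^q$ be its annihilator for the natural pairing. For a finite set $S\subset\ff[G]^q$, put
\[X(S):=\{x\in(\ff^q)^G:\ \langle g\ph,x\rangle=0\text{ for all }g\in G,\ \ph\in S\}.\]
The next lemma is a variant of the formulas in \cite{GS}.

\begin{lem}\label{lem:linear}
Suppose that for every sufficiently large finite $S\subset X^\perp$ the limit
\[\delta(S):=\lim_n\frac{\dim X(S)^{N_n}}{v_n}\]
exists, and that the closure of $\bigcup_nX(S)^{N_n}$ contains $X$. Then the Haar measure $\mu$ of $X$ has periodic entropy $\inf_S\delta(S)\log|\ff|$.
\end{lem}
\begin{proof}
Fix $S$ and $\eta>0$. If $P_x$ is close to $\mu$, then the syndrome $(\langle g\ph,x\rangle)_{g\in G/N_n,\,\ph\in S}$ has at most $\eta v_n$ non-zero entries. For small $\eta$ there are at most $e^{\eps v_n}$ such syndromes. The points with a given syndrome form a coset of $X(S)^{N_n}$. This proves (U).

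The groups $X(S)^{N_n}$ increase with $n$, so their Haar measures converge to the Haar measure of the closure of their union. This closure lies between $X$ and $X(S)$. Its Haar measure is therefore close to $\mu$ when $S$ is large. This proves (L).
\end{proof}

We return to $\Gamma$ and $Z\subset(\ff^E)^\Gamma$, and write $Z=X(S_0)$. By a diagonal argument, we replace $(\Gamma_n)_n$ by a subsequence such that $\dim X(S)^{\Gamma_{n,m}}/[\Gamma:\Gamma_{n,m}]$ converges for every finite $S$ and every finite $m$. We also arrange that no $\gamma_i$ lies in $\Gamma_0$. The estimates \eqref{eq:rates} remain valid.

We do not know that the $\Gamma_n$-periodic points are dense in $Z$. So we pass to a subshift, by killing the factors of $Z$ which have dimension zero along $(\Gamma_n)_n$. This is modelled on the algebraic Pinsker factor of \cite{Hayes}.

\begin{prop}\label{prop:seed}
There is a linear subshift $X\subset Z$ whose Haar measure $\mu$ is mixing and has periodic entropy $t_m$ along $(\Gamma_{n,m})_n$, where $t_\infty=0$ and
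\[\frac{c\log|\ff|}m\leq t_m\leq\frac{|E|\log|\ff|}m\qquad(m<\infty).\]
\end{prop}
\begin{proof}
Put $v_n:=[\Gamma:\Gamma_n]$. For $\ph\in\ff[\Gamma]^E$ define
\[T_\ph:Z^{\Gamma_n}\to\ff^{\Gamma/\Gamma_n},\qquad (T_\ph x)(g):=\langle g\ph,x\rangle.\]
Its kernel is $X(S_0\cup\{\ph\})^{\Gamma_n}$, so $\operatorname{rank}(T_\ph)/v_n$ converges. Let $I$ be the set of $\ph$ for which the limit is zero. Since $(T_{\gamma\ph}x)(g)=(T_\ph x)(g\gamma)$, the set $I$ is a left submodule, and it contains $S_0$. Let $X$ be its annihilator. Then $X\subset Z$ and $X^\perp=I$.

Let $S$ be finite with $S_0\subset S\subset I$. The space $X(S)^{\Gamma_n}$ has codimension $o(v_n)$ in $Z^{\Gamma_n}$. If $\psi\notin I$, then $T_\psi$ is non-zero on $X(S)^{\Gamma_n}$ for large $n$. As this space is invariant, $\psi$ itself does not vanish on it. Hence the closure of $\bigcup_nX(S)^{\Gamma_n}$ contains $X$.

For every $m$ we have
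\[X(S)^{\Gamma_n}\subset X(S)^{\Gamma_{n,m}}\subset Z^{\Gamma_{n,m}},\]
and the first space has dimension at least $(c-o(1))v_n$. So Lemma \ref{lem:linear} applies to each of the chains $(\Gamma_{n,m})_n$. The bounds on $t_m$ follow from $[\Gamma_n:\Gamma_{n,m}]\leq m$ and \eqref{eq:rates}.

An algebraic action is mixing when every non-zero character has finite stabilizer. The character group of $X$ is $\ff[\Gamma]^E/I$. Suppose that $\psi-\gamma\psi\in I$ with $\gamma\neq1$. For $x$ in a subspace of codimension $o(v_n)$ of $Z^{\Gamma_n}$, the function $T_\psi x$ is invariant under right multiplication by $\gamma$. Such functions form a space of dimension $o(v_n)$, because the order of $\gamma$ in $\Gamma/\Gamma_n$ tends to infinity. Thus $\psi\in I$, and $\mu$ is mixing.
\end{proof}

\subsection{The value $-\infty$}

As in \cite{Carderi}, we exclude models by using expanders. We need to do so with a mixing action which contributes no entropy along another chain.

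Embed $\Gamma$ with finite index in $\SL_2(\bz)$. By Selberg's theorem (see \cite{Lubotzky}), the principal congruence subgroups of level $2^n$ cut out a normal chain $(\Lambda'_n)_n$ of $\Gamma$ with property $(\tau)$. So there is a constant $C$ such that every $\sigma:\Gamma/\Lambda'_n\to\ff_2$ differs from a constant on a proportion at most $C\sum_i\Pr_g[\sigma(g)\neq\sigma(g\gamma_i)]$ of the points. In particular, for every $\gamma\in\Gamma$,
\begin{equation}\label{eq:expander}
\Pr_g[\sigma(g)\neq\sigma(g\gamma)]\leq2C\sum_i\Pr_g[\sigma(g)\neq\sigma(g\gamma_i)].
\end{equation}
Fix also a normal chain $(\Lambda_n)_n$ which is cofinal among the finite index subgroups of $\Gamma$. Discarding initial terms, we assume that no $\gamma_i$ lies in $\Lambda_0$ or $\Lambda'_0$.

\begin{prop}\label{prop:infty}
There is a mixing $\Gamma$-invariant measure $\kappa$, on a shift with finite alphabet, with the following properties.
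\begin{enumerate}
\item It has periodic entropy $0$ along $(\Lambda_n)_n$.
\item Let $\iota:\Gamma\to G$ be an embedding with $\iota^{-1}(N_n)=\Lambda'_n$ for all $n$. Then there is $\co\ni\kappa^\iota$ such that $\Omega_n(\co)$ is empty for all $n$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a vertex $o$ of $T$. Choose $j$ so large that $\beta:=|\ff|^{-j}$ satisfies $\beta<1/2$ and $2C\beta\sum_i\operatorname{dist}(o,\gamma_io)<1/4$. Let $x$ be a Haar random element of the $j$-fold product of $Z$, viewed as a function from the edges of $T$ to $\ff^j$. Let $\sigma$ be chosen uniformly among the two functions from the vertices of $T$ to $\ff_2$ such that
\begin{equation}\label{eq:spin}
\sigma(u)\neq\sigma(u')\iff x(uu')=0\qquad\text{for every edge }uu'.
\end{equation}
Let $\kappa$ be the law of $(x,\sigma)$.

Every word of a local code extends to an element of $Z$, by working outwards in the tree. As $r\geq2$, the values of $x$ on two adjacent edges are uniform and independent. Given the value on one edge, the restrictions of $x$ to its two sides are independent. Therefore, for a geodesic $e_1,\ldots,e_l$ with $l\geq2$, the following are mutually independent: the restriction of $x$ to $e_1$ and all edges behind it, the values $x(e_2),\ldots,x(e_{l-1})$, and the restriction to $e_l$ and all edges beyond it.

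A function of finitely many coordinates of $(x,\sigma)$ can be written $f=f_0+(-1)^{\sigma(o)}f_1$, where $f_0,f_1$ depend on finitely many coordinates of $x$. Its mean is that of $f_0$. Consider the correlation of $f$ with the $\gamma$-translate of another such function $f'$, for $\gamma$ large. The mixed terms vanish by the symmetry $\sigma\mapsto\sigma+1$. The term with $f_0$ and $f_0'$ is the product of the means. The remaining term is $O\big((1-2\beta)^{\operatorname{dist}(o,\gamma o)}\big)$, by \eqref{eq:spin} and the independence above. So $\kappa$ is mixing.

(1) Periodic measures are dense among the invariant measures of a full shift over a finitely generated free group \cite{Bowen03}. Since the chain is cofinal, this gives (L) with $t=0$.

By cofinality and Lemma \ref{lem:cyclic}, $\rho(\Lambda_n)\to0$. The count of syndromes in Lemma \ref{lem:linear} then leaves at most $e^{\eps[\Gamma:\Lambda_n]}$ possibilities for the $x$-coordinate of a model. Given $x$, the function $\sigma$ on the connected graph $\Lambda_n\backslash T$ is determined up to a constant by the set of edges where \eqref{eq:spin} fails. This set has small density, so (U) follows.

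(2) For an $N_n$-fixed point, apply \eqref{eq:expander} on each $\iota(\Gamma)$-orbit and average. We see that the marginal on $\iota(\Gamma)$ of its orbit measure satisfies, for every $\gamma$, the closed condition
\[\Pr[\sigma(o)\neq\sigma(\gamma o)]\leq2C\sum_i\Pr[\sigma(o)\neq\sigma(\gamma_io)].\]
For $\kappa$ the right side is less than $1/4$, while the left side tends to $1/2$ as $\gamma\to\infty$. So a neighbourhood of $\kappa^\iota$ contains none of these orbit measures.
\end{proof}

\subsection{Actions with many entropies}

Apply Proposition \ref{prop:chains} to the finite families
\[\cn_n:=\{\Lambda_n,\Lambda'_n\}\cup\{\Gamma_{n,m}:1\leq m\leq\infty\},\]
and let $\iota_k$ be the resulting embeddings.

\begin{proof}[Proof of Theorem \ref{thma}]
Let $a$ be the action of $G$ on the product
\[\kappa^{\iota_0}\times\prod_{k\geq1}\mu^{\iota_k},\]
where $\mu$ and $\kappa$ come from Propositions \ref{prop:seed} and \ref{prop:infty}. It is a product of mixing actions, so it is mixing.

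Let $t\in[0,\infty]$. The numbers $t_k$ are positive, tend to $0$ and have infinite sum. Hence there is a set $J$ of positive integers with $\sum_{k\in J}t_k=t$: take each $k$ in turn whenever the partial sum stays at most $t$. Prescribe the chains
\[\Lambda_{0,n}:=\Lambda_n,\qquad\Lambda_{k,n}:=\begin{cases}\Gamma_{n,k}&\text{if }k\in J,\\ \Gamma_{n,\infty}&\text{if }k\geq1,\ k\notin J,\end{cases}\]
and let $(N_n)_n$ be given by Proposition \ref{prop:chains}. By Lemma \ref{lem:coind}, the factor of index $k$ has periodic entropy $t_k$ if $k\in J$, and $0$ otherwise. Lemma \ref{lem:product} gives $\heb_{(N_n)}(a)=t$. The same computation applies to the algebraic action obtained by omitting $\kappa^{\iota_0}$.

For $t=-\infty$, prescribe $\Lambda_{k,n}:=\Lambda'_n$ for all $k$. By Proposition \ref{prop:infty}, the sets $\Omega_n(\co)$ in \eqref{eq:def} are empty when $\co$ is small.
\end{proof}

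\begin{proof}[Proof of Corollary \ref{crlb}]
Take the product of $\mu^{\iota_1}$ with the uniform Bernoulli shift on $\ff^G$. It is a mixing linear subshift over a finite alphabet. For each $m$, prescribe $\Lambda_{k,n}:=\Gamma_{n,m}$ for all $k$. By Lemmas \ref{lem:product}, \ref{lem:coind} and \ref{lem:linear}, the entropy along the resulting chain is $\log|\ff|+t_m$. These values are positive, and infinitely many of them are distinct. The Rokhlin entropy is finite and at least $\log|\ff|+t_1$, which exceeds the value for $m=\infty$.
\end{proof}

\subsection{A factor of a Bernoulli shift}

Put $p_0:=r|V|$ and $p_1:=|E|$. Consider the map which sends a family of local codewords, one at each vertex of $T$, to the differences of the two values on each oriented edge. It is a convolution operator $(\ff^{p_0})^\Gamma\to(\ff^{p_1})^\Gamma$ with kernel isomorphic to $Z$. It is onto, since the local words can be chosen one after another, working outwards in the tree.

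\begin{proof}[Proof of Theorem \ref{thmc}]
Write $G=L\times L'$ with $L=L'=F_2$, and let $\iota_1:\Gamma\to L$ be as above. Applying our operator on each coset of $\iota_1(\Gamma)$ gives a surjective convolution operator $B:(\ff^{p_0})^L\to(\ff^{p_1})^L$. If $s_1,s_2$ are the generators of $L'$, let
\[\partial:\ff^{L'}\to(\ff^2)^{L'},\qquad(\partial f)(g):=\big(f(gs_i)-f(g)\big)_{i=1,2}.\]
It is onto, and its kernel consists of the constants. Let $B$ and $\partial$ act on functions on $G$ through the first and second variable respectively, so that they commute. Define the linear subshift of finite type
\[U:=\{(u,u')\in(\ff^{p_1})^G\times(\ff^{2p_0})^G:\ \partial u=Bu'\}.\]

The map $f\mapsto(Bf,\partial f)$ sends $(\ff^{p_0})^G$ onto $U$. Indeed, given $(u,u')\in U$, choose $f$ with $\partial f=u'$. Then $u-Bf$ depends only on the first variable. So it equals $Bf'$ for some $f'$ depending only on the first variable, and $f+f'$ is a preimage.

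Hence the Haar measure of $U$ is a factor of a Bernoulli shift, and periodic points are dense in $U$ along every normal chain. Its entropy is finite for every sofic approximation because the alphabet is finite. It is positive because every non-trivial factor of a Bernoulli shift has positive sofic entropy \cite{Kerr14}.

Fix $m<\infty$. Let $(N_n)_n$ be a normal chain of $L$ with $\iota_1^{-1}(N_n)=\Gamma_{n,m}$ for $n\geq1$, and let $(N'_n)_n$ be any normal chain of $L'$. Denote the indices by $v_n$ and $v'_n$. On periodic points we have
\[\dim\coker B=\big(p_1-p_0+\rho(\Gamma_{n,m})\big)v_n,\qquad\dim\coker\partial=v'_n+1.\]
The map $(u,u')\mapsto\partial u-Bu'$ goes from a space of dimension $(p_1+2p_0)v_nv_n'$ to one of dimension $2p_1v_nv'_n$. Its cokernel is $\coker B\otimes\coker\partial$. Therefore
\[\frac{\dim U^{N_n\times N'_n}}{v_nv'_n}=2p_0-p_1+\big(p_1-p_0+\rho(\Gamma_{n,m})\big)\Big(1+\frac1{v'_n}\Big),\]
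which tends to $p_0+\rho_m$, where $\rho_m:=\lim_n\rho(\Gamma_{n,m})$. By Lemmas \ref{lem:linear} and \ref{lem:product}, the entropy along $(N_n\times N'_n)_n$ is $(p_0+\rho_m)\log|\ff|$. By \eqref{eq:rates} we have $c/m\leq\rho_m\leq|E|/m$, so infinitely many values occur.
\end{proof}

\end{document}
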